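\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Wu}{\mathrm{Wu}}

\title{Circle Actions, Bordism, and Minimal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed simply connected manifold of dimension five, six or seven. We show that $M$ has a $T$-structure, and that it has a polarized one exactly when its Euler characteristic is zero. It follows that the minimal entropy of $M$ always vanishes, and that its minimal volume vanishes if and only if $\chi(M)=0$. This answers, in these dimensions, a question of Paternain and Petean. The main tool is a surgery theorem for circle actions which holds in every dimension.
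\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is a question raised by Paternain and Petean \cite{PP}. Does every closed simply connected manifold of dimension at least five have an $F$-structure, and can the structure be polarized when the dimension is odd? They answered the first part in dimension five. We answer both parts in dimensions five, six and seven, and we determine which simply connected $6$-manifolds have a polarized structure. We do not settle the question in dimension eight or higher.

Let $M$ be a closed smooth manifold. Its \emph{minimal volume}, introduced by Gromov \cite{Gromov}, is
\[ \MinVol(M)=\inf\{\mathrm{Vol}(M,g) : |\sec_g|\le 1\}. \]
Its \emph{minimal entropy} $h(M)$ is the infimum of the topological entropy of the geodesic flow over all metrics of volume one. We say that $M$ \emph{collapses with curvature bounded below} if it has metrics with $\sec\ge -1$ and arbitrarily small volume. All three notions are governed by local circle actions.

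\begin{definition}\label{def-T}
A \emph{$T$-structure} on $M$ is a finite open cover $\{U_i\}$ with a smooth circle action on each $U_i$, nontrivial on every component, such that each $U_i\cap U_j$ is invariant under both actions and the two actions commute on it. It is \emph{polarized} if none of the actions has a fixed point and, on each intersection $\bigcap_{i\in I}U_i$, the orbits of the resulting torus action have constant dimension.
\end{definition}

These are special cases of the $F$-structures and polarized $F$-structures of Cheeger and Gromov \cite{CG}.

\begin{theorem}[Cheeger--Gromov, Paternain--Petean]\label{known}
If $M$ has a polarized $T$-structure, then $\MinVol(M)=0$ \cite{CG}. If $M$ has a $T$-structure, then $h(M)=0$ and $M$ collapses with curvature bounded below \cite[Theorems A and B]{PP}.
\end{theorem}

In dimension four, simple connectivity does not suffice: by work of LeBrun \cite{LeBrun}, complex surfaces of general type have no $F$-structure (see \cite{PP}). In dimension five, Paternain and Petean used Barden's classification \cite{Barden} to put a $T$-structure on every simply connected manifold. They polarized it for spin manifolds and for some non-spin ones, and left the remaining cases open. Koll\'ar \cite{Kollar} later determined which simply connected $5$-manifolds have a circle action without fixed points. In dimensions six and seven we know of earlier results only for special families; see for instance \cite{Torres}.

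Our approach is suggested by Song's work on geometric quantization \cite{Song}. There a problem is first localized near a closed set. The boundary of a neighborhood of this set is then given a \emph{good cover} by commuting locally free circle actions, and is closed off by a cap. Over an $r$-fold overlap the cap is modelled on $\C^r$ with its standard torus action, as in Lerman's cuts \cite{Lerman}. A polarized $T$-structure is essentially a good cover without an ambient group. We use the same local model to trade one global circle action, near a given submanifold, for a good cover which is adapted to that submanifold. We can then cut there and attach a cap. Only the method of \cite{Song} is used, and none of its theorems.

\begin{definition}
A \emph{framed link} in an $n$-manifold is a finite family of disjoint embedded spheres, possibly of different dimensions, with trivialized normal bundles. \emph{Surgery on the link} replaces the tubular neighborhood $S^k\times D^{n-k}$ of every component by $D^{k+1}\times S^{n-k-1}$. The spheres $\{0\}\times S^{n-k-1}$ are the \emph{belt spheres}.
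\end{definition}

For a circle action on $N$, we write $N^\circ$ for the open set on which the action is free. Here are the results of the paper.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected manifold of dimension $5$, $6$ or $7$. Then $M$ has a $T$-structure. It has a polarized $T$-structure if and only if $\chi(M)=0$.
\end{theorem}

\begin{corollary}\label{cor}
For such a manifold:
\begin{enumerate}
\item $\MinVol(M)=0$ if and only if $\chi(M)=0$. In particular, every closed simply connected manifold of dimension $5$ or $7$ has zero minimal volume.
\item $h(M)=0$, and $M$ collapses with curvature bounded below.
\end{enumerate}
\end{corollary}

Part (2) applies, for example, to all simply connected compact complex threefolds, including those of general type. Theorem \ref{main} rests on the following statement, in which the dimension is arbitrary.

\begin{theorem}\label{surgery}
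Let $N$ be a closed connected $n$-manifold with an effective circle action without fixed points. Let $M$ be obtained from $N$ by surgery on a framed link in $N^\circ$ whose components have dimensions between $1$ and $n-3$.
\begin{enumerate}
\item $M$ has a $T$-structure.
\item If $n$ is odd, $M$ has a polarized $T$-structure.
\item If the components can be grouped into pairs whose dimensions differ by one, $M$ has a polarized $T$-structure.
\end{enumerate}
\end{theorem}

The closest earlier results are the connected sum constructions of Soma \cite{Soma} and Gromov \cite{Gromov}, and the surgery theorem of \cite[\S5]{PP}, which requires the sphere to be in special position with respect to the orbits. Our caps are of the same kind as theirs. What is new is that nothing is assumed about the position of the link: an orbit may meet it many times. The bound $n-3$ cannot be raised, since surgery on a knot in $S^3$ can give a hyperbolic manifold.

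\section{Basic Properties of $T$-Structures}

This section collects three elementary constructions. For a framed submanifold $X$ we write $c$ for the codimension. It may vary from one component to another, and formulas involving $c$ are to be read on each component. We do not distinguish framings which are homotopic or differ by a constant linear map, since they give the same surgeries.

\begin{definition}\label{standard}
A $T$-structure is \emph{standard along} a closed framed submanifold $X$ if one member of the cover has the form
\[ U_*=S^1\times X\times\R^{c-1}, \]
where $X=\{1\}\times X\times\{0\}$ has the product framing, the circle acts on the first factor, and the set $\{|u|\le 2\}$ meets no other member. Here $u$ is the coordinate in $\R^{c-1}$. We denote this circle action by $C$.
\end{definition}

\begin{lemma}[Capping]\label{cap}
Suppose that $N$ has a polarized $T$-structure which is standard along $X$. Let $M$ be obtained by replacing a compact piece of $\{|u|<1\}$ by another manifold, and let $\Omega\subset M$ be what becomes of $\{|u|<2\}$. Suppose that $A$ is a circle action on $\Omega$, nontrivial on every component, which preserves the shell $\{1<|u|<2\}$ and commutes with $C$ on it. Then $M$ has a $T$-structure. It has a polarized one if, in addition:
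\begin{itemize}
\item[(a)] the generators of $A$ and $C$ are linearly independent on the shell;
\item[(b)] each component $\Sigma$ of the fixed set of $A$ is a closed manifold with a free circle action, and has a neighborhood $\Sigma\times D^{2j}$, disjoint from the shell, on which $A$ is scalar multiplication in $D^{2j}\subset\C^j$.
\end{itemize}
\end{lemma}

\begin{proof}
Replace $U_*$ by the two sets $\{|u|>1\}$ and $\Omega$, with the actions $C$ and $A$. The only new overlap is the shell, so this is a $T$-structure. For the second statement, remove the fixed set of $A$ from $\Omega$, and add the sets $\Sigma\times\inte D^{2j}$, chosen disjoint, with the free actions on the factors $\Sigma$. No action now has a fixed point. The new overlaps are the shell and the sets $\Sigma\times(\inte D^{2j}\setminus 0)$, and there all orbits have dimension two.
\end{proof}

A \emph{round surgery} on a framed copy of $S^1\times S^k$ replaces $S^1\times S^k\times D^c$ by $S^1\times D^{k+1}\times S^{c-1}$. The next lemma is due to Asimov \cite{Asimov}. We recall the proof because we need it to be local.

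\begin{lemma}\label{round}
Let $S^k$ and $S^{k+1}$, with $1\le k\le n-4$, be disjoint framed spheres in a connected open subset $O$ of an $n$-manifold. Surgery on both spheres has the same effect, relative to the complement of $O$, as round surgery on some framed $S^1\times S^k\subset O$.
\end{lemma}

\begin{proof}
Split $S^1$ into two arcs $I_0$ and $I_1$. A round surgery is the surgery on $\{\mathrm{pt}\}\times S^k$, with $\mathrm{pt}\in I_0$, followed by the surgery on a $(k+1)$-sphere $S'$. The sphere $S'$ consists of $I_1\times S^k$ and two parallel copies of the core disc of the first surgery.

Begin with $X_0=\partial D^2\times S^k$, where $D^2$ is a small disc in the normal directions of the given $S^k$, and use the product framing. The first surgery is then the given one on $S^k$. The sphere $S'$ bounds a $(k+2)$-disc, made of a part of $D^2\times S^k$ and an arc of parallel core discs.

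Now take the framed connected sum of $X_0$ with $S^{k+1}$ along an arc in $O$ starting on $I_1\times S^k$. By general position the arc can be chosen to miss that disc. The result is again a copy of $S^1\times S^k$. The first surgery is unchanged, and $S'$ has become isotopic to $S^{k+1}$. Finally, the framing of $S'$ can be adjusted to the given one by changing the framing on a small disc in $I_1\times S^k$.
\end{proof}

The last construction is a well-known fibre sum; see \cite{GL}.

\begin{lemma}\label{sum}
Let $N$ be a closed simply connected $n$-manifold, $n\ge 6$, with a free circle action. Then
\[ N\,\#\,(S^{n-4}\times S^4)\,\#\,(S^3\times S^{n-3}) \]
also has a free circle action.
\end{lemma}

\begin{proof}
Let $T_0$ be $S^{n-4}\times S^3$ minus an open disc. Remove an invariant tube $S^1\times D^{n-1}$ from $N$ and glue in $S^1\times T_0$. The result has a free circle action.

The core of the tube is an unknotted circle in a ball, because $N$ is simply connected. Its two framings differ by the generator of $\pi_1SO(n-1)$. This loop extends to a circle action on $T_0$, given by rotating a plane in $S^3$, so the result does not depend on the framing. For the standard framing, the complement of the tube is $N\#(D^2\times S^{n-2})$, and we obtain $N\#\partial(D^2\times T_0)$.

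The manifold $D^2\times T_0$ is a ball with two handles attached along a trivial framed link. Hence it is $(S^{n-4}\times D^5)\,\natural\,(S^3\times D^{n-2})$.
\end{proof}

\section{Orbits through a Framed Submanifold}

The aim of this section is the following theorem, which is the heart of the paper.

\begin{theorem}[Localization]\label{local}
Let $N$ be a closed connected $n$-manifold with an effective circle action without fixed points. Let $X\subset N^\circ$ be a closed framed submanifold whose components have codimension at least three. After an isotopy of $X$, there is a polarized $T$-structure on $N$ which is standard along $X$.
\end{theorem}

The orbits through $X$ will be enclosed in an immersed submanifold of codimension two, and near it we replace the given action by rotations of the normal planes. Where $r$ branches cross, the $r$ rotations commute, so we are free to choose among them. Near $X$ we keep only the rotation of its own branch.

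Let $\xi$ be the generator of the action and $\pi:N^\circ\to N^\circ/S^1$ the projection.

\begin{lemma}\label{position}
After an isotopy of $X$, there is a closed submanifold $P\subset N^\circ$ of codimension three, containing $X$, with the following properties.
\begin{enumerate}
\item The map $f:Q=S^1\times P\to N^\circ$, $f(\theta,p)=\theta\cdot p$, is a self-transverse immersion with an invariant normal framing.
\item The framing of $X$ consists of a framing in $P$, the vector $\xi$, and the framing of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The framing gives a hypersurface $H=X\times\inte D^{c-1}$ containing $X$. We use the following theorem of Gromov \cite[4.4.1]{EM}; see also \cite{RS}. Let $K$ be a compact polyhedron of positive codimension in a hypersurface $H$, and let $G_t$ be a homotopy of hyperplane fields along $H$ with $G_0=TH$. Then, after an isotopy of $K$ in $H$, a neighborhood of $K$ in $H$ can be isotoped so that its tangent planes are arbitrarily close to $G_1$.

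Since $H$ retracts onto $X$ and $\dim X\le n-3$, any two nowhere zero sections of $T^*N|_H$ are homotopic. So $TH$ is homotopic to a hyperplane field transverse to $\xi$. After an isotopy and a shrinking of $H$, we may therefore assume that $H$ is transverse to $\xi$.

On components with $c=3$, put $P=X$. On the others, put $P=X\times S^{c-3}$, where $S^{c-3}\subset D^{c-2}\subset D^{c-1}$ is a small sphere which is flat near the origin and passes through it. In both cases $P$ is framed in $H$, compatibly with $X$, and $\pi|_P$ is an immersion. Small perturbations of $\pi|_P$ lift to small isotopies of $P$, so we may assume that $\pi|_P$ is self-transverse. The map $f$ is the pullback of $\pi|_P$ by $\pi$, and its normal bundle is that of $P$ in $H$. This gives (1) and (2).
\end{proof}

Write $D_\rho=\{z\in\C:|z|<\rho\}$, and suppose that $\Phi:Q\times D_\rho\to N^\circ$ is a local diffeomorphism extending $f$. A \emph{sheet} over $x\in N$ is a point of $\Phi^{-1}(x)$. Near $x$, a sheet defines a complex function $z$ and the two coordinate vector fields of $D_\rho$. Two sheets over $x$ are \emph{compatible} if the vector fields of each commute with the vector fields of the other and annihilate the function of the other.

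\begin{lemma}\label{tube}
For some $\rho>0$, the map $f$ extends to an equivariant local diffeomorphism $\Phi:Q\times D_\rho\to N^\circ$ which induces the framing of $f$ up to homotopy, and for which distinct sheets over the same point are compatible.
\end{lemma}

\begin{proof}
A vector field defined near a submanifold $S$ is \emph{Euler-like} if it vanishes on $S$ and its linearization induces the identity on the normal bundle. By \cite[\S2]{BLM}, such a field is the Euler field of a unique germ of tubular neighborhood of $S$. By uniqueness, if the field is tangent to a submanifold containing $S$, then that submanifold corresponds to a subbundle.

Let $N_r$ be the compact set of points with at least $r$ preimages under $f$. By descending induction on $r$, we construct $\Phi$ near $f^{-1}(N_r)\times\{0\}$, with compatible sheets, and we deform the framing so that it agrees there with the one induced by $\Phi$.

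Suppose that this is done for $r+1$. The set $S=N_r\setminus N_{r+1}$ is a submanifold. The framings of the $r$ branches through it identify its normal bundle locally with $\C^r$. At points of $S$ close to $N_{r+1}$, the sum of the radial fields of the $r$ sheets is an invariant Euler-like field tangent to all $r$ branches. Its tubular neighborhood is the one swept out by the commuting coordinate fields of these sheets. Near any other point of $S$, an Euler-like field tangent to the branches exists by self-transversality.

These conditions are convex. A partition of unity and averaging over $S^1$ thus give an invariant Euler-like field along all of $S$, tangent to the branches and unchanged close to $N_{r+1}$. Its tubular neighborhood identifies a neighborhood of $S$ locally with a neighborhood of $S\times 0$ in $S\times\C^r$, and the $i$-th branch with $\{z_i=0\}$. Define $\Phi$ on the $i$-th branch by varying $z_i$.

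This definition is equivariant, has compatible sheets, and agrees with the previous one along the part of $S$ close to $N_{r+1}$. After shrinking their domains, the two fit together. The induced framing equals the given one along $S$, so a linear homotopy makes them equal near $S$. This completes the induction.

For $r=1$ we obtain $\Phi$ near $Q\times\{0\}$. It is locally injective and $Q$ is compact, so a uniform $\rho$ exists.
\end{proof}

Let $(q,z)$ be a sheet over $x$. By \emph{moving} this sheet we mean following a path $\Phi(q,z(t))$ with $z(0)=z$ and $z(t)\in D_\rho$. \emph{Rotating} it is the special case $z(t)=e^{it}z$.

\begin{lemma}\label{move}
When one sheet over $x$ is moved, every other sheet over $x$ follows continuously and keeps its coordinate $z$. Moves of different sheets commute with each other and with the circle action.
\end{lemma}

\begin{proof}
The path lifts locally through $\Phi$, starting at any other sheet. By uniqueness of lifts, this lift never meets the moving sheet. By compatibility, its coordinate $z$ is constant. It therefore stays in a compact set $Q\times\{z\}$ and exists for all time. The moves commute because the vector fields do and because $\Phi$ is equivariant.
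\end{proof}

Take $0<5\epsilon<\rho$, and let $\lambda$ be a continuous function with values in $[0,1]$ which is $0$ on $[0,4\epsilon]$ and $1$ on $[5\epsilon,\infty)$. Given $y\in Q\times\{|z|\le4\epsilon\}$, move every sheet over $\Phi(y)$, including $y$ itself, from $z$ to $\lambda(|z|)z$. Then $y$ ends at a point of $Q\times\{0\}$. This defines a map
\[ \kappa:Q\times\{|z|\le 4\epsilon\}\longrightarrow Q . \]
It is continuous, because sheets with $|z|\ge5\epsilon$ are not moved. By Lemma \ref{move}, it is equivariant, and it is unchanged when any sheet with $|z|\le4\epsilon$ is rotated. As $\epsilon\to0$, its distance from the projection to $Q$ tends uniformly to zero.

\begin{proof}[Proof of Theorem \ref{local}]
Choose a finite open cover $\{O_a\}$ of $P$ so fine that $f$ is injective on $S^1\times(\overline O_a\cup\overline O_b)$ whenever $O_a\cap O_b\ne\emptyset$. Since $f$ is injective on $\{1\}\times P$, there is a closed arc $J\subset S^1$, with $1$ in its interior, such that $f$ is injective on $J\times P$. Put
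\begin{align*}
V_a&=\{y:\ \epsilon<|z|<4\epsilon,\ \ \kappa(y)\in S^1\times O_a\},\\
Z&=\{y:\ 2\epsilon\le|z|\le3\epsilon,\ \ \kappa(y)\in J\times P\}.
\end{align*}
A local diffeomorphism which is injective on a compact set is injective near it. Hence, for small $\epsilon$:
\begin{itemize}
\item[(i)] $\Phi$ is injective on $V_a\cup V_b$ whenever $O_a\cap O_b\neq\emptyset$;
\item[(ii)] $\Phi$ is injective on a neighborhood of the compact set $Z$, and on $J\times P\times D_{4\epsilon}$;
\item[(iii)] the interior of $Z$ contains $\{1\}\times P\times\{|z|=5\epsilon/2\}$.
\end{itemize}
By (ii), the set $Z'=\Phi^{-1}(\Phi(Z))\setminus Z$ is closed. It consists of the sheets which we discard. Define the open sets
\begin{equation}\label{cover}
U_0=N\setminus\Phi\big(Q\times\{2\epsilon\le|z|\le3\epsilon\}\big),\qquad U_a=\Phi(V_a\setminus Z').
\end{equation}
On $U_0$ we use the given action. On $U_a$ we use the rotation of the sheet in $V_a$, which is unique by (i). We check the conditions of Definition \ref{def-T}.

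\emph{The sets cover $N$.} A point $x\notin U_0$ has a sheet with $2\epsilon\le|z|\le3\epsilon$. If $x\in\Phi(Z)$, choose this sheet in $Z$. In either case the sheet lies in some $V_a$ and not in $Z'$.

\emph{Invariance and commutation.} Rotating a sheet with $|z|<4\epsilon$ preserves $|z|$ on every sheet and preserves $\kappa$. It therefore preserves membership in $V_a$, $Z$, $Z'$ and $U_0$. So all intersections are invariant under the rotations defined on them. Since $U_0$ misses $\Phi(Z)$, we have $U_0\cap U_a=U_0\cap\Phi(V_a)$, which is also invariant under the given action. The actions commute by Lemma \ref{move}.

\emph{Polarization.} The rotations have no fixed points, since $z\neq0$ on $V_a$. By compatibility, $\xi$ and the generators of the rotations of distinct sheets are linearly independent. If $O_a\cap O_b\neq\emptyset$, then $U_a$ and $U_b$ use the same sheet throughout their intersection, by (i). Otherwise $V_a\cap V_b=\emptyset$, and they use distinct sheets throughout. So the dimension of the orbits is constant on each intersection.

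It remains to make the structure standard. The set $\Phi(Z)$ misses $U_0$, and on it every $U_a$ acts by rotating the sheet in $Z$. By (ii), we can push $X$ by an isotopy to $\Phi(\{1\}\times X\times\{5\epsilon/2\})$. Write $z=te^{i\alpha}$. Take $\alpha$ as the coordinate in $S^1$. As coordinates in $\R^{c-1}$, after rescaling, take the normal coordinates of $X$ in $P$, the angle $\theta$, and $t-5\epsilon/2$. By (iii), this gives an open set
\[ U_*=S^1\times X\times\R^{c-1}\subset\Phi(Z). \]
On it the rotation is the action on the first factor, and by Lemma \ref{position} the product framing is that of $X$. Add $U_*$ to the cover \eqref{cover}, and remove the invariant compact set $\{|u|\le2\}$ from every $U_a$. The result is a polarized $T$-structure which is standard along $X$.
\end{proof}

\section{Caps for Framed Links}

In this section we prove Theorem \ref{surgery}. By Theorem \ref{local}, we only need to find a circle action $A$ as in Lemma \ref{cap} near each component.

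\subsection{General Case}
Apply Theorem \ref{local} to the link, and consider a component $S^k$, with $c=n-k\ge3$. Let $B$ be a small round ball about $(1,0)$ in $S^1\times\R^{c-1}$. The surgery removes $S^k\times\inte B$ and glues in $D^{k+1}\times\partial B$. The group
\[ G=SO(k+1)\times SO(c-1) \]
acts on the resulting manifold $\Omega$. It preserves the shell and commutes with $C$ on it. Any circle in $G$ can serve as $A$ in Lemma \ref{cap}. This proves part (1).

\subsection{Odd-Dimensional Case}
Let $n$ be odd, so that exactly one of $k+1$ and $c-1$ is even.

If $k+1$ is even, let $A\subset SO(k+1)$ be scalar multiplication. Its fixed set is the belt sphere $\{0\}\times\partial B$, of odd dimension $c-1$. A neighborhood of it is a part of $D^{k+1}\times\partial B$.

If $c-1$ is even, let $A\subset SO(c-1)$ be scalar multiplication. Its fixed set is
\[ \Sigma=(I\times S^k)\cup(D^{k+1}\times\partial I)\cong S^{k+1}, \]
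where $I$ is the part of $S^1\times\{0\}$ outside $\inte B$. This sphere has odd dimension. The coordinate $u$ trivializes its normal bundle equivariantly.

In both cases the fixed sphere has the free Hopf action, so (b) holds. On the shell, $A$ has no fixed points and acts trivially on the factor $S^1$, so (a) holds. This proves part (2).

\subsection{Paired Case}
The set $N^\circ$ is connected. Join the two spheres of each pair by an arc in $N^\circ$, so that the pairs have disjoint connected neighborhoods. By Lemma \ref{round}, $M$ is obtained by round surgeries on a framed submanifold $X$ whose components have the form $S^1\times S^k$ and codimension at least three.

Apply Theorem \ref{local} to $X$. The round surgery removes $S^1\times S^k\times\inte B$ and glues in $S^1\times D^{k+1}\times\partial B$. Let $A$ rotate the circle factor of $X$. This action extends freely to $\Omega$, and on the shell it commutes with $C$ and is independent of it. Lemma \ref{cap} gives part (3), and the proof of Theorem \ref{surgery} is complete. \qed

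\section{Bordism to Manifolds with a Circle Action}

We now show that Theorem \ref{surgery} reaches all simply connected manifolds in our range of dimensions.

\begin{theorem}\label{bordism}
Every closed simply connected manifold $M$ of dimension $n\in\{5,6,7\}$ is obtained from a manifold $N$ by surgery on a framed link as in Theorem \ref{surgery}. For $n=6$, the link consists of $r$ two-spheres and $s$ three-spheres, where $\chi(M)=2(s-r)$.
\end{theorem}

The point is that all the surgeries are performed at once. For spin $6$-manifolds with torsion-free homology, a description of this kind goes back to Wall \cite{Wall}.

Put $\mathcal B=BSpin$ if $M$ is spin and $\mathcal B=BSO$ otherwise. The stable tangent bundle gives a map $M\to\mathcal B$ which is onto on $\pi_2$, and $\pi_1\mathcal B=\pi_3\mathcal B=0$. We use three standard facts.

\begin{itemize}
\item[(F1)] $\Omega_n^{Spin}=0$ for $n=5,6,7$, and $\Omega_n^{SO}=0$ for $n=6,7$ \cite{Stong}.
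\item[(F2)] By surgery in the interior, a compact $m$-dimensional $\mathcal B$-manifold $W$ can be changed so that $W\to\mathcal B$ is $\lfloor m/2\rfloor$-connected \cite[\S3]{Kreck}.
\item[(F3)] A simply connected cobordism of dimension at least six, with simply connected ends, has a handle decomposition with one $j$-handle for each cyclic summand of its $j$-th relative homology group, and one further $(j+1)$-handle for each finite summand \cite{Smale}, \cite[Chapter VIII]{Kosinski}.
\end{itemize}

We also use the Wu manifold $\Wu=SU(3)/SO(3)$. It is simply connected, has $H_2=\Z/2$, and is not spin.

\subsection{Dimension Five}
Suppose first that $M$ is an oriented boundary; this holds if $M$ is spin. Let $N=S^5$ in the spin case, and let $N$ be the nontrivial $S^3$-bundle over $S^2$ otherwise. Each is the sphere bundle of a complex vector bundle, so it bounds and has a free circle action.

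By (F1) and (F2), there is a cobordism $W$ from $N$ to $M$ with $W\to\mathcal B$ $3$-connected. Both $(W,N)$ and $(W,M)$ are $2$-connected. By duality, $H_*(W,N)$ is free and concentrated in degree three. By (F3), $M$ is obtained from $N$ by surgery on a link of $2$-spheres.

If $M$ does not bound, then $M\cong\Wu\#M_1$ with $M_1$ simply connected and spin \cite{Barden}. The circle $\mathrm{diag}(t,t,t^{-2})$ acts effectively on $\Wu$. It has no fixed points, because it is not conjugate into $SO(3)$. Take $N=\Wu$, and place the link for $M_1$ in a ball in $N^\circ$.

\subsection{Dimension Six}
In the spin case, let $N_6=S^3\times S^3$. Otherwise, let $N_6$ be the circle bundle over $(S^2\times S^3)\#\Wu$ whose Euler class generates $H^2(S^2\times S^3)$. In both cases $N_6$ is simply connected, has a free circle action, and $\pi_2N_6\to\pi_2\mathcal B$ is an isomorphism.

Choose a cobordism $W$ from $N_6$ to $M$ with $W\to\mathcal B$ $3$-connected. Both $(W,N_6)$ and $(W,M)$ are $2$-connected. Hence $H_*(W,N_6)$ lies in degrees three and four, and is free in degree four. By (F3), $W$ has only $3$-handles and $4$-handles.

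The attaching spheres of the $3$-handles are null-homotopic in $W$, and therefore in $N_6$, since $\pi_2N_6\cong\pi_2W$. By general position they form a trivial link. Their framings are standard because $\pi_2SO(4)=0$. So the level between the two kinds of handles is $N_6\#r(S^3\times S^3)$, and $M$ is obtained from it by surgery on $s$ three-spheres, for some $r$ and $s$.

By Lemma \ref{sum}, the manifold
\[ N=N_6\,\#\,r(S^3\times S^3)\,\#\,r(S^2\times S^4) \]
has a free circle action. We add to the link one sphere $S^2\times\{\mathrm{pt}\}$ in each summand $S^2\times S^4$; surgery on it removes that summand. Finally, $\chi(N)=0$, a surgery on a $3$-sphere raises $\chi$ by two, and a surgery on a $2$-sphere lowers it by two.

\subsection{Dimension Seven}
In the spin case, let $N_7=S^7$. Otherwise, let $N_7$ be the circle bundle over $\C P^3\#N_6$ whose Euler class generates $H^2(\C P^3)$, where $N_6$ is the non-spin manifold above. Again $N_7$ is simply connected, has a free circle action, and $\pi_2N_7\cong\pi_2\mathcal B$.

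Write $Y_\ell$ for the result of surgery on a framed link $\ell\subset Y$.

\begin{lemma}\label{whitney}
Let $Y$ be a closed simply connected $7$-manifold, $\ell_1$ a framed link of $3$-spheres and $4$-spheres, and $\ell_2$ a framed link of $3$-spheres. Suppose that each component of $\ell_2$ has intersection number zero with each $4$-sphere of $\ell_1$. Then $Y_{\ell_1}$ is obtained from $Y_{\ell_2}$ by surgery on a framed link of $3$-spheres and $4$-spheres.
\end{lemma}

\begin{proof}
By general position and the Whitney trick, $\ell_2$ can be isotoped off $\ell_1$. The interiors of the Whitney discs miss both links, since $2+4<7$. In $Y_{\ell_2}$, take the union of $\ell_1$ with the belt spheres of $\ell_2$.
\end{proof}

Choose disjoint $2$-spheres in $M$ which generate the kernel of $w_2:H_2(M)\to\Z/2$. They have trivial normal bundles. Surgery on them gives a simply connected manifold $M'$ with $\pi_2M'\cong\pi_2\mathcal B$. Let $b_1,\dots,b_p\subset M'$ be the belt spheres. They are framed $4$-spheres, and surgery on them returns $M$.

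By (F1) and (F2), $M'$ bounds an $8$-manifold $W$ with $W\to\mathcal B$ $4$-connected. Then $\pi_2M'\cong\pi_2W$ and $\pi_3W=0$, so $(W,M')$ is $3$-connected and $H_3(W)=0$. By duality, $H_4(W)$ is free and $H_j(W)=0$ for $j\ge5$.

By (F3), $W$ is obtained by attaching $4$-handles to a submanifold $E$. Here $E$ is a ball in the spin case, and otherwise a ball with one $2$-handle and one $3$-handle. The boundary $\partial E$ is simply connected, and
\begin{equation}\label{E}
H_2(\partial E)\cong H_2(E)\cong H_2(W),\qquad H_3(\partial E)=H_3(E)=H_4(E)=0 .
\end{equation}
Let $R\subset H_4(W)$ consist of the classes which have a nonzero multiple in the span of the $[b_i]$. It is a direct summand, say of rank $r$.

\begin{lemma}\label{spheres}
A basis of $R$ is represented by disjoint embedded $4$-spheres in the interior of $W\setminus E$ with trivial normal bundles.
\end{lemma}

\begin{proof}
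The $b_i$ are framed spheres in $\partial W$. So the intersection form and $p_1(W)$ vanish on $R$.

We first show that each $x\in R$ is spherical. In the spin case this is the Hurewicz theorem. In the other case, we have $w_2^2\equiv p_1 \pmod 2$, and Wu's formula gives $\langle w_4+w_2^2,x\rangle\equiv x\cdot x$. Thus $p_1$, $w_2^2$ and $w_4$ all vanish on $x$. All torsion in the homology of $BSO$ has order two, so $x$ maps to zero in $H_4(BSO)$. Whitehead's exact sequence \cite{Whitehead}
\[ \pi_4(W)\longrightarrow H_4(W)\longrightarrow\Gamma(\pi_2W) \]
is natural, and $\pi_2W\cong\pi_2BSO$. Hence $x$ maps to zero in $\Gamma(\pi_2W)$ and is spherical.

As $W$ is simply connected and the intersection numbers vanish, the Whitney trick represents a basis of $R$ by disjoint embedded spheres. By general position they miss the spine of $E$, which has dimension at most three, so they can be pushed off $E$. Their normal bundles have zero Euler class and zero $p_1$, and are therefore trivial.
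\end{proof}

\begin{proposition}\label{seven}
The manifold $M$ is obtained from $N_7\#r(S^3\times S^4)$ by surgery on a framed link of $3$-spheres and $4$-spheres.
\end{proposition}

\begin{proof}
Join tubular neighborhoods of the spheres of Lemma \ref{spheres} to $E$ along arcs. We obtain
\[ E'=E\,\natural\,r(S^4\times D^4)\subset W,\qquad \partial E'=\partial E\,\#\,r(S^3\times S^4). \]
By \eqref{E}, the only nonzero group $H_j(W,E')$ is the free group $H_4(W)/R$, in degree four. The cobordism $W\setminus\inte E'$ is simply connected, so by (F3) it consists of $4$-handles.

The intersection number of $b_i$ with the belt sphere of one of these handles is the coefficient of that handle in $[b_i]\in H_4(W,E')$. It is zero, since $[b_i]\in R$. Apply Lemma \ref{whitney} to $Y=M'$, with $\ell_1=\bigcup b_i$ and with $\ell_2$ the union of these belt spheres. It shows that $M=(\partial E')_\ell$ for a framed link $\ell$ of $3$-spheres and $4$-spheres.

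Next, take a cobordism $W'$ from $\partial E$ to $N_7$ with $W'\to\mathcal B$ $4$-connected. The inclusions of both ends are $3$-connected, so by duality and (F3), $W'$ consists of $4$-handles. Thus $N_7=(\partial E)_{\ell'}$ for a framed link $\ell'$ of $3$-spheres. By \eqref{E}, its components are null-homologous. Regard $\ell'$ as a link in the first summand of $\partial E'$. Then its components are still null-homologous, and
\[ (\partial E')_{\ell'}=N_7\,\#\,r(S^3\times S^4). \]
Lemma \ref{whitney}, applied to $\ell$ and $\ell'$, finishes the proof.
\end{proof}

By Lemma \ref{sum}, the manifold $N=N_7\#2r(S^3\times S^4)$ has a free circle action. To the link of Proposition \ref{seven} we add one sphere $S^3\times\{\mathrm{pt}\}$ in each of the $r$ extra summands. Surgery on this link in $N$ gives $M$. This completes the proof of Theorem \ref{bordism}. \qed

\section{Vanishing of the Minimal Volume}

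We can now combine the surgery theorem with the bordism theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Present $M$ as in Theorem \ref{bordism}. By Theorem \ref{surgery}(1), $M$ has a $T$-structure. If $n=5$ or $7$, then $\chi(M)=0$, and Theorem \ref{surgery}(2) gives a polarized one. If $n=6$ and $\chi(M)=0$, then the link has as many $2$-spheres as $3$-spheres, and Theorem \ref{surgery}(3) gives a polarized one.

Conversely, the Chern--Gauss--Bonnet formula gives a constant $C_n$ with
\begin{equation}\label{GB}
|\chi(M)|\le C_n\MinVol(M).
\end{equation}
If $M$ has a polarized $T$-structure, then the right-hand side is zero by Theorem \ref{known}, so $\chi(M)=0$.
\end{proof}

Corollary \ref{cor} follows from Theorem \ref{main}, Theorem \ref{known} and \eqref{GB}.

\begin{remark}
The dimension is restricted only in Theorem \ref{bordism}. For $n\ge8$, a bordism to $M$ generally has handles of three or more indices, and we do not know how to attach them all at once to a manifold with a circle action. Theorem \ref{surgery} cannot simply be applied twice, because the second link need not lie in a region where a single circle acts.
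\end{remark}

\end{document}
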